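\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem*{convention}{Convention}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n_+}
\newcommand{\pa}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\allowdisplaybreaks

\begin{document}

\title{\Large\bf The Han--Li conjecture in all dimensions and its counterpart for negative scalar curvature}
\author{Claude}
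\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Han--Li conjecture: on a compact manifold with boundary of dimension $n\geq3$, every conformal class with positive Yamabe constant contains a metric with scalar curvature $1$ and any prescribed constant boundary mean curvature. The metric can be chosen of least energy, and this energy is strictly below that of the model spherical cap unless the manifold is conformal to the hemisphere. We also prove the corresponding existence conjecture of Almaraz and Wang for negative scalar curvature. Hence a pair of constants occurs as scalar curvature and boundary mean curvature in every positive conformal class if and only if it occurs for a geodesic ball in a space form. One case of the proof uses the positive mass theorem in arbitrary dimension.

\medskip
{\bf 2020 MSC:} 53C18, 53C21, 35J66, 35B33.

{\bf Keywords:} boundary Yamabe problem, Han--Li conjecture, mountain pass, weighted Poincar\'e inequality, positive mass theorem.
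\end{abstract}

\tableofcontents

\section{Introduction}

The Yamabe problem with boundary asks for a conformal metric with constant scalar curvature and constant boundary mean curvature. Its study divides according to which of the two constants vanishes. For minimal boundary, minimizers were obtained by Escobar \cite{E2} and by Brendle and S.~Chen \cite{BC}. For zero scalar curvature they were obtained by Escobar \cite{E3}, Marques \cite{M1,M2}, Almaraz \cite{Al} and S.~Chen \cite{Ch}. In both problems the last cases rest on the Positive Mass Theorem (PMT); see Mayer and Ndiaye \cite{MN} for a topological method that gives solutions without it. Here we prescribe both constants, and neither has to vanish.

Throughout, $(M,g_0)$ is a smooth compact connected Riemannian manifold of dimension $n\geq3$ with non-empty boundary. We write $R_g$ for the scalar curvature, $\nu$ for the outward unit normal, and $h_g$ for the mean curvature of $\pa M$, normalized to be $1$ for the unit ball. Put
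\[
c_n=\frac{n-2}{4(n-1)},\qquad \beta=\frac{(n-2)^2}{n-1},\qquad 2^*=\frac{2n}{n-2},\qquad 2^\#=\frac{2(n-1)}{n-2}.
\]
For $g\in[g_0]$ and $u\in H^1(M)$ let
\begin{gather*}
E[u]=\int_M(|\nabla u|^2+c_nR_gu^2)\,d\mu_g+\frac{n-2}{2}\int_{\pa M}h_gu^2\,d\sigma_g,\\
\cA[u]=\int_Mu_+^{2^*}d\mu_g,\qquad \cB[u]=\int_{\pa M}u_+^{2^\#}d\sigma_g .
\end{gather*}
These quantities are unchanged when $(g,u)$ is replaced by $(w^{4/(n-2)}g,u/w)$. The Yamabe constant is $Y(M,\pa M,[g_0])=c_n^{-1}\inf_{u>0}E[u]/\cA[u]^{2/2^*}$. We always assume that it is positive, so that $E^{1/2}$ is an equivalent norm on $H^1(M)$. Given $K,H\in\R$, consider
\begin{equation}\label{eq:I}
I[u]=E[u]-(n-2)^2K\cA[u]-\beta H\cB[u].
\end{equation}
We write $I_H$ when $H$ varies. By the maximum principle and Cherrier's regularity theorem \cite{Cher}, the non-zero critical points of $I$ are the smooth positive solutions of
\begin{equation}\label{eq:main}
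\begin{cases}
L_gu:=-\Delta_gu+c_nR_gu=n(n-2)Ku^{\frac{n+2}{n-2}}&\text{in }M,\\[2pt]
B_gu:=\pa_\nu u+\frac{n-2}{2}h_gu=(n-2)Hu^{\frac{n}{n-2}}&\text{on }\pa M.
\end{cases}
\end{equation}
For such $u$, the metric $4u^{4/(n-2)}g$ has scalar curvature $n(n-1)K$ and boundary mean curvature $H$. Only the ratio $K:H|H|$ matters, since the metric can be rescaled.

\begin{conjecture}[Han--Li \cite{HL1}]
If $Y(M,\pa M,[g_0])>0$ and $K>0$, then \eqref{eq:main} has a positive solution for every $H\in\R$.
\end{conjecture}

Han and Li \cite{HL1,HL2} proved this for locally conformally flat manifolds with umbilic boundary, and for $n\geq5$ when $\pa M$ has a non-umbilic point. Building on X.~Chen and Sun \cite{CS}, X.~Chen, Ruan and Sun \cite{CRS} proved it for $n\leq7$. For $n\geq8$ they treated umbilic boundaries on which the Weyl tensor of $M$ is not identically zero, and spin manifolds that are conformally flat to high order at a boundary point. This left open the case where $n\geq 8$, the boundary is umbilic, and the Weyl tensor vanishes on $\pa M$ but not on $M$. Recently Gong, Kim, Musso and Wei \cite{GKMW1,GKMW2} showed that, away from the hemisphere, the solution set is compact for every $H$ when $n\leq8$, and that compactness can fail for very negative $H$ when $n\geq9$. So the conjecture cannot follow from a priori estimates for all solutions.

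For negative scalar curvature there is a parallel question.

\begin{conjecture}[Almaraz--Wang {\cite[Conjecture 1.2]{AW}}]
If $Y(M,\pa M,[g_0])>0$ and $K<0$, then \eqref{eq:main} has a positive solution for every $H>\sqrt{-K}$.
\end{conjecture}

Almaraz and Wang proved a priori estimates for this problem when $n=3$, and when $M$ is locally conformally flat with umbilic boundary. The existence results for $K<0$ in \cite{HL1,CMR} concern non-positive Yamabe constant.

Call $(K,H)$ \emph{admissible} if $K>0$, or if $K\leq0$ and $H>\sqrt{-K}$. Equivalently, $H$ is the boundary mean curvature of a geodesic ball in the simply connected space form of curvature $K$. Our main result settles both conjectures.

\begin{theorem}\label{thm:main}
Let $n\geq3$ and $Y(M,\pa M,[g_0])>0$. For every admissible pair $(K,H)$ there is a smooth metric $g\in[g_0]$ with $R_g=n(n-1)K$ in $M$ and $h_g=H$ on $\pa M$.
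\end{theorem}

\begin{remark}
The range of $(K,H)$ is optimal. By Escobar \cite{E1}, a conformal metric on the hemisphere with constant scalar curvature and constant boundary mean curvature is a geodesic ball in a space form. So no other pair occurs in that class.
\end{remark}

For $K\geq0$ we also obtain the analogue of the Aubin--Schoen inequality. Let $S$ be the energy of the model ball, defined in \eqref{eq:S} below, and let
\[
\ell=\inf_{u_+\not\equiv0}\ \sup_{s>0}I[su].
\]

\begin{theorem}\label{thm:level}
Let $n\geq3$ and $Y(M,\pa M,[g_0])>0$, and let $(K,H)$ be admissible with $K\geq0$. Then $\ell$ is the least energy of a positive solution of \eqref{eq:main}, and it is attained. Moreover $\ell\leq S$, with equality if and only if $(M,g_0)$ is conformal to the hemisphere.
\end{theorem}

\begin{remark}
The cases $K=0$ and $H=0$ follow from the works quoted in the first paragraph and the PMT; our proof covers them at no extra cost. The PMT enters only in Section \ref{sec:global}. For non-spin manifolds of dimension $n\geq8$ it is a recent result, and we give the references after Theorem \ref{thm:PMT}.
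\end{remark}

We now outline the proof. Let $d=[(n-2)/2]$. As in \cite{Br1,BC,CS,CRS}, the choice of test function depends on whether the metric, in conformal Fermi coordinates, is Euclidean up to order $d$ at a boundary point. If it is, the energy drops below $S$ because the mass is positive. If it is not, one needs the sign of a quadratic form in the first non-zero jet of the metric. For a general jet, the estimate of \cite{CS} contains a boundary term whose sign is unfavourable when $H<0$; see \cite[Section 5.1]{CRS}.

We avoid general jets by choosing the point. If the boundary is conformally flat, we expand the metric in the distance $t$ to the boundary along a whole open piece of $\pa M$, and we concentrate at a point where the first non-trivial coefficient is non-zero. The leading jet is then $t^kA$ for a constant trace-free matrix $A$. For this jet we use a correction term of the type introduced for $k=2$ in \cite[Section 5.2]{CRS}, which in turn develops ideas of Marques \cite{M1} and Almaraz \cite{Al}. We leave its profile in $t$ free. The quadratic form then reduces to a one-dimensional integral, and a weighted Poincar\'e inequality on the half-line shows that this integral is negative for all $n$, $K$, $H$ and $k<(n-2)/2$ at once. The borderline order $k=(n-2)/2$ produces a logarithm whose coefficient is computed directly.

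For $K<0$ there are two further difficulties. The functional tends to $+\infty$ along rays, and Palais--Smale sequences are not known to be bounded. We replace rays by a path of hyperbolic balls of varying radius. As in Cruz-Bl\'azquez, Malchiodi and Ruiz \cite{CMR}, we combine a subcritical approximation with Struwe's monotonicity trick \cite{St,J}. The approximate solutions are then bounded in $H^1$ by means of a Pohozaev identity and a linear isoperimetric inequality, in every dimension and without Morse index information.

Section \ref{sec:pre} contains the preliminaries, the normal form of the metric, and the statement of the test function estimate. That estimate is proved in Sections \ref{sec:global} and \ref{sec:local}. Section \ref{sec:pos} completes the proofs for $K\geq0$, and Section \ref{sec:neg} does so for $K<0$. Two elementary lemmas are proved in Appendix \ref{sec:app}.

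\section{Preliminaries}\label{sec:pre}

\begin{convention}
Points of $\Rn$ are written $y=(x,t)$ with $x\in\R^{n-1}$ and $t=y^n\geq0$. Indices $a,b,c,e$ run from $1$ to $n-1$, indices $i,j,l$ run from $1$ to $n$, and repeated indices are summed. We set $B_r^+=\{y\in\Rn:|y|<r\}$ and $B_r'=B_r^+\cap\{t=0\}$. The symbol $O_2(|y|^\sigma)$ denotes a quantity whose derivatives of order $j\leq2$ are $O(|y|^{\sigma-j})$. The number $K$ is fixed, and $\cJ$ is a compact interval such that $(K,H)$ is admissible for all $H\in\cJ$. All estimates in Sections \ref{sec:pre}--\ref{sec:local} are uniform in $H\in\cJ$.
\end{convention}

The pair $(K,H)$ is admissible exactly when $\omega(t):=K+(t+H)^2$ is positive on $[0,\infty)$. In that case put
\[
D=\omega(t)+|x|^2,\qquad U=U_H=D^{-\frac{n-2}{2}}.
\]
Then $D$ is comparable to $(1+|y|)^2$, and $U$ solves \eqref{eq:main} on the Euclidean half-space. The metric $4U^{4/(n-2)}\delta$ is that of the model ball with one boundary point removed. In particular, \eqref{eq:main} is solvable when $M$ is conformal to the hemisphere. By the Liouville theorems of Li--Zhu \cite{LZ} and Chipot--Shafrir--Fila \cite{CSF}, every positive $C^2$ solution on $\Rn$ has the form $\e^{-(n-2)/2}U((x-x')/\e,t/\e)$ with $\e>0$ and $x'\in\R^{n-1}$.

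Let $E_0,\cA_0,\cB_0$ be the values of $E,\cA,\cB$ at $U$ on $(\Rn,\delta)$, and set
\begin{equation}\label{eq:S}
S=S(H)=E_0-(n-2)^2K\cA_0-\beta H\cB_0 .
\end{equation}
With $T_0=\int_{\Rn}|\nabla_xU|^2$, the energy of $U(x/\lambda,t)$ is $\lambda^{n-1}(S-T_0)+\lambda^{n-3}T_0$. This is stationary at $\lambda=1$, so
\begin{equation}\label{eq:ST}
S=\frac{2}{n-1}\int_{\Rn}|\nabla_xU|^2\,dy>0.
\end{equation}
Differentiation also gives
\begin{equation}\label{eq:trace}
c_n\pa_i\pa_j(U^2)-\pa_iU\pa_jU=-2(n-2)c_nD^{1-n}\delta_{ij}.
\end{equation}

The model ball is a critical point with respect to the metric as well (compare \cite[Proposition 2.1]{ABL}). We need this in the following form.

\begin{lemma}\label{lem:first}
Let $\gamma$ be a symmetric $2$-tensor on $\Rn$ with $\gamma_{an}=0$ on $\{t=0\}$ and $|\pa^j\gamma|\leq C(1+|y|)^{-j}$ for $j\leq2$. Then the value of $I[U]$ computed in the metric $\delta+s\gamma$ has zero derivative at $s=0$.
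\end{lemma}

The next lemma is a form of the conformal Fermi coordinates of Marques \cite{M1} in which the boundary metric is prescribed. Both lemmas are proved in the appendix.

\begin{lemma}\label{lem:collar}
Let $\bar g$ be a metric on $\pa M$ conformal to the one induced by $g_0$, and let $N\geq1$. There is $g\in[g_0]$ inducing $\bar g$ whose expression $g=dt^2+g_t$ in a geodesic collar satisfies $\det(\bar g^{-1}g_t)=1+O(t^N)$.
\end{lemma}

\begin{proposition}\label{prop:normal}
There are $x_0\in\pa M$, $g\in[g_0]$ and coordinates $y=(x,t)$ centered at $x_0$ such that
\begin{equation}\label{eq:fermi}
g=dt^2+(\exp\gamma)_{ab}\,dx^adx^b,\qquad\tr\gamma=O(|y|^{n+1}),
\end{equation}
with $\gamma$ smooth, and such that one of the following holds.
\begin{enumerate}
\item[(A)] $\gamma=O(|y|^{d+1})$.
\item[(B)] $\gamma=\Gamma+O(|y|^{k+1})$, where $1\leq k\leq d$ and $\Gamma=t^kA+P(x)\not\equiv0$. Here $A$ is a constant trace-free symmetric matrix, and $P=0$ unless $k=2$. The entries of $P$ are quadratic forms in $x$, and
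\begin{equation}\label{eq:P}
P_{aa}=0,\qquad P_{ab}x^b=0,\qquad\pa_bP_{ab}=0.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Given $x_0\in\pa M$, choose $\bar g$ and conformal normal coordinates $x$ on $\pa M$ at $x_0$ with $\det\bar g=1+O(|x|^{n+1})$, as in \cite[Section 5]{LP}. For $n=3$ take $\bar g$ flat near $x_0$. Then $\log\bar g=P+O(|x|^3)$ with $P_{ab}=-\frac13\overline W_{acbe}(x_0)x^cx^e$, where $\overline W$ is the Weyl tensor of $\pa M$. This $P$ satisfies \eqref{eq:P}, and it vanishes only if $\overline W(x_0)=0$. Lemma \ref{lem:collar} with $N=n+1$ gives \eqref{eq:fermi}, with $\gamma(0)=0$ and $h_g=0$.

If $n=3$, then $d=0$ and (A) holds. If $n\geq4$ and $\pa M$ has a non-umbilic point, take it as $x_0$. Then (B) holds with $k=1$.

Now let $\pa M$ be umbilic. It is then totally geodesic for $g$, so $\pa_t\gamma(x,0)=0$ and $\gamma=P+t^2A+O(|y|^3)$. If $n=4,5$, then $d=1$ and (A) holds. If $n\geq6$ and $\overline W\not\equiv0$, choose $x_0$ with $\overline W(x_0)\neq0$. Then (B) holds with $k=2$.

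It remains to consider $n\geq6$ and $\overline W\equiv0$. By the Weyl--Schouten theorem we may choose $\bar g$ flat in a boundary chart, with Euclidean coordinates $x$. Lemma \ref{lem:collar} now gives $\gamma(x,0)=0$ and $\tr\gamma=O(t^{n+1})$ throughout the chart. If $\pa_t^j\gamma(\cdot,0)\equiv0$ for all $j\leq d$, then (A) holds. Otherwise let $k\leq d$ be the least $j$ for which this fails, so that $\gamma=t^kA(x)+O(t^{k+1})$ with $\tr A(x)=0$. Translate the origin to a point where $A(x)\neq0$. Then (B) holds with $P=0$.
\end{proof}

Both theorems rest on the following estimate.

\begin{proposition}\label{prop:test}
Suppose that $(M,g_0)$ is not conformal to the hemisphere. For small $\e>0$ there are non-negative functions $u_{\e,H}\in H^1(M)$, depending continuously on $H\in\cJ$, and positive numbers $\eta_\e\to0$, such that uniformly in $H\in\cJ$
\begin{gather}
|E[u_{\e,H}]-E_0|+|\cA[u_{\e,H}]-\cA_0|+|\cB[u_{\e,H}]-\cB_0|=o(\sqrt{\eta_\e}),\label{eq:test1}\\
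I_H[u_{\e,H}]\leq S(H)-\eta_\e.\label{eq:test2}
\end{gather}
\end{proposition}

\section{The case of a flat boundary point with PMT}\label{sec:global}

In this section we prove Proposition \ref{prop:test} under alternative (A). For $K>0$, an estimate of this kind is in \cite[Section 3]{CRS}. We give a short argument for all $K$, working on the asymptotically flat manifold as in \cite{LP}.

\begin{theorem}[PMT]\label{thm:PMT}
Let $(\hat M,\hat g)$ be a complete connected scalar-flat manifold of dimension $n\geq3$ with minimal boundary. Suppose that the complement of a compact set has coordinates $z\in\Rn\setminus B^+_{r}$ in which $\hat g=\delta+\hat\gamma$, with $\hat\gamma=O_2(|z|^{-\tau})$ for some $\tau>\frac{n-2}2$ and $\hat\gamma_{an}=0$ on $\{z^n=0\}$. Then
\[
\mathfrak m=\lim_{r\to\infty}\int_{\{|z|=r,\ z^n>0\}}(\pa_j\hat\gamma_{ij}-\pa_i\hat\gamma_{jj})\frac{z^i}{r}\,d\sigma\geq0,
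\]
and $\mathfrak m=0$ only if $(\hat M,\hat g)$ is isometric to $\Rn$.
\end{theorem}

This is due to Almaraz, Barbosa and de Lima \cite[Theorem 1.1]{ABL} when $n\leq7$ or $\hat M$ is spin. Their doubling argument \cite[Section 4]{ABL} derives it from the PMT without boundary in the same dimension. That theorem is now available in all dimensions: see Schoen--Yau \cite{SY}, Brendle--Wang \cite{BW} and Khuri--Wang--Wang \cite[Theorem 1.1]{KWW}. The resulting boundary version is recorded in \cite[Sections 1 and 2]{GKMW2}.

\begin{proof}[Proof of Proposition \ref{prop:test} in case (A)]
Put $\tau=\frac n2-\frac34$. Then $\tau<d+1$, $\tau<n-2$ and $n-2<2\tau<n-1$. Let $G>0$ be the Green's function of $(L_g,B_g)$ with pole $x_0$, normalized by $|y|^{n-2}G\to1$; see \cite[Appendix B]{AS}. By \eqref{eq:fermi} and (A), we have $L_g|y|^{2-n}=O(|y|^{\tau-n})$ and $B_g|y|^{2-n}=O(|y|^2)$. Green's representation formula and Schauder estimates on half-annuli therefore give
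\[
G=|y|^{2-n}\big(1+O_2(|y|^\tau)\big).
\]
Hence $\hat M=M\setminus\{x_0\}$ with $\hat g=G^{4/(n-2)}g$ satisfies the hypotheses of Theorem \ref{thm:PMT} in the coordinates $z=y/|y|^2$. The condition on $\hat\gamma_{an}$ holds because $g_{an}=0$ and the differential of the inversion preserves the normal direction along the boundary.

Suppose that $\mathfrak m=0$. Pull back the bubble for the pair $(1,0)$ by the isometry $\hat M\to\Rn$ and multiply it by $G$. The product solves \eqref{eq:main} for that pair away from $x_0$, and it lies between two positive constants. So it extends to a smooth positive solution on $M$. The associated metric is the completion of a punctured hemisphere, which contradicts our hypothesis. Thus $\mathfrak m>0$.

Let $0\leq\zeta\leq1$ be a smooth radial function with $\zeta=0$ for $|z|\leq r_0$ and $\zeta=1$ for $|z|\geq2r_0$, where $r_0$ is large. Regard $\gamma^\circ=\zeta\hat\gamma$ as a tensor on all of $\Rn$, and put
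\[
\dot R=\pa_i\pa_j\gamma^\circ_{ij}-\Delta\gamma^\circ_{jj},\qquad\dot h=-\pa_n\gamma^\circ_{aa}.
\]
These are the linearizations of $R$ and $2(n-1)h$ at $\delta$. Since $R_{\hat g}=0$ and $h_{\hat g}=0$, we have $\dot R=O(|z|^{-2\tau-2})$, and $\dot h=O(|z|^{-2\tau-1})$ on the boundary. Both are integrable, and the divergence theorem gives
\begin{equation}\label{eq:mass}
\int_{\Rn}\dot R+\int_{\R^{n-1}}\dot h=\mathfrak m.
\end{equation}

Set $V(z)=\e^{(n-2)/2}U(\e z)$ and define
\[
v=(1-\zeta)V(0)+\zeta V\quad\text{on }\hat M,\qquad u_{\e,H}=Gv,
\]
with $\zeta=0$ outside the end. Near $x_0$, $u_{\e,H}$ is the Kelvin transform of $V$ multiplied by $1+O_2(|y|^\tau)$, so it belongs to $H^1(M)$. By conformal invariance and a cut-off at $x_0$, the quantities $E,\cA,\cB$ of $u_{\e,H}$ equal those of $v$ on $(\hat M,\hat g)$. On a fixed compact set, $v$ and $V$ are $O(\e^{(n-2)/2})$ and their gradients are $O(\e^{n/2})$. So, up to errors $O(\e^{n-1})$, these three quantities are
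\[
\int_{\Rn}|\nabla V|^2_{g^\circ}\,d\mu_{g^\circ},\qquad\int_{\Rn}V^{2^*}d\mu_{g^\circ},\qquad\int_{\R^{n-1}}V^{2^\#}d\sigma_{g^\circ},\qquad\text{where }g^\circ=\delta+\gamma^\circ.
\]
Expand them in powers of $\gamma^\circ$. Since $|\gamma^\circ|\leq C|z|^{-\tau}$ and $2\tau<n-1$, rescaling shows that the linear terms are $O(\e^\tau)$ and the remainders are $O(\e^{2\tau})$.

The three integrals contain no curvature terms. Hence, by Lemma \ref{lem:first} and scale invariance, the total contribution of their linear terms to $I$ is
\[
-c_n\Big(\int_{\Rn}\dot R\,V^2+\int_{\R^{n-1}}\dot h\,V^2\Big).
\]
Now $\e^{2-n}V^2\to U(0)^2$ boundedly. So \eqref{eq:mass} and dominated convergence give
\[
I[u_{\e,H}]=S-c_nU(0)^2\,\mathfrak m\,\e^{n-2}+o(\e^{n-2}).
\]
As $\tau>\frac{n-2}2$, both \eqref{eq:test1} and \eqref{eq:test2} hold with $\eta_\e$ a small multiple of $\e^{n-2}$.
\end{proof}

\section{The case of a non-zero jet of order at most $d$}\label{sec:local}

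We now assume alternative (B), so that $n\geq4$ and $2k\leq n-2$. Put $f(t)=t^k$, and let
\[
\Lambda(r)=1\quad\text{if }2k<n-2,\qquad\Lambda(r)=\log r\quad\text{if }2k=n-2.
\]

\subsection{Expansion of the energy}

By a \emph{correction} we mean a smooth function $\phi=A(x,x)\psi(|x|,t)$ on $\Rn$ with
\begin{equation}\label{eq:growth}
|\phi|+(1+|y|)|\nabla\phi|\leq C(1+|y|)^{k+2-n}.
\end{equation}
Define $U_\e(y)=\e^{-(n-2)/2}U(y/\e)$, $\phi_\e(y)=\e^{k-(n-2)/2}\phi(y/\e)$ and
\[
u_{\e,H}=\chi\,(U_\e+\phi_\e).
\]
Here $\chi$ is a non-negative cut-off function, equal to $1$ on $B_\rho^+$ and supported in $B_{2\rho}^+$. We fix $\rho$ so small that $|\phi_\e|\leq U_\e/2$ on $B_{2\rho}^+$ for $\e\leq\rho$. Set
\begin{align}
\cQ_r(\phi)={}&\int_{B_r^+}\big(|\nabla\phi|^2-n(n+2)KD^{-2}\phi^2\big)-nH\int_{B_r'}D^{-1}\phi^2\nonumber\\
&+\int_{B_r^+}\Big(-2fA_{ab}\pa_aU\pa_b\phi+\frac12f^2|A\nabla_xU|^2-\frac{c_n}{4}\big(f'^2|A|^2+|\pa P|^2\big)U^2\Big).\label{eq:Q}
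\end{align}

\begin{lemma}\label{lem:expand}
As $\e\to0$, the left side of \eqref{eq:test1} is $O(\e^{2k}\Lambda(1/\e))$, and
\[
I[u_{\e,H}]=S+\e^{2k}\cQ_{\rho/\e}(\phi)+o\big(\e^{2k}\Lambda(1/\e)\big).
\]
\end{lemma}

\begin{proof}
Errors of size $O(\e^{n-2})$ are negligible. By \eqref{eq:fermi}, replacing $\gamma$ by its trace-free part causes only such errors. So we may assume $\tr\gamma=0$, and then $d\mu_g=dy$, $d\sigma_g=dx$ and $h_g=0$. The region $|y|\geq\rho$ also contributes $O(\e^{n-2})$, both to the integrals for $u_{\e,H}$ and to those for $U_\e$ on $\Rn$.

With $\varrho=\e+|y|$ we have
\[
|\nabla U_\e|+U_\e^{\frac n{n-2}}\leq C\varrho^{-1}U_\e,\qquad|\phi_\e|+\varrho|\nabla\phi_\e|\leq C\varrho^kU_\e.
\]
For trace-free $\gamma$, the scalar curvature satisfies (see \cite[Proposition 26]{Br2})
\[
R_g=\pa_a\pa_b\gamma_{ab}-\pa_a(\gamma_{ab}\pa_c\gamma_{bc})+\tfrac12\pa_a\gamma_{ab}\pa_c\gamma_{bc}-\tfrac14|\pa\gamma|^2+O(|\gamma|^2|\pa^2\gamma|+|\gamma||\pa\gamma|^2).
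\]
Since $\pa_b\Gamma_{ab}=0$, it follows that $\pa_a\pa_b\gamma_{ab}=O(|y|^{k-1})$ and
\begin{align*}
R_g&=\pa_a\pa_b\gamma_{ab}-\tfrac14|\pa\Gamma|^2+O(|y|^{2k-1}),\\
g^{ab}&=\delta_{ab}-\gamma_{ab}+\tfrac12(\Gamma^2)_{ab}+O(|y|^{2k+1}).
\end{align*}
Insert these in $I$ and expand the two nonlinear terms to second order in $\phi_\e$. There are four kinds of terms besides those giving $S$.

First, the terms that are linear in $\phi_\e$ and do not involve $\gamma$ vanish one by one. Indeed $U$ is radial in $x$, and $A(x,x)$ has mean zero on each sphere $\{|x|=\text{const}\}$.

Second, the terms that are linear in $\gamma$ and do not involve $\phi_\e$ are
\[
\int_{B_\rho^+}\big(c_n\pa_a\pa_b\gamma_{ab}\,U_\e^2-\gamma_{ab}\pa_aU_\e\pa_bU_\e\big).
\]
This is $O(\e^{n-2})$, by two integrations by parts in $x$, \eqref{eq:trace} and $\tr\gamma=0$.

Third, the terms that are quadratic in $(\Gamma,\phi_\e)$ add up to $\e^{2k}\cQ_{\rho/\e}(\phi)$. Here we use $P\nabla_xU=0$, which follows from \eqref{eq:P}, and $|\pa\Gamma|^2=f'^2|A|^2+|\pa P|^2$.

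Fourth, all other terms are bounded by a multiple of
\[
\int_{B_\rho^+}\varrho^{2k-1}U_\e^2+\int_{B_\rho'}\varrho^{2k}U_\e^2=O(\e^{2k+1}|\log\e|+\e^{n-2}).
\]
This proves the expansion of $I$.

In $\cA$ and $\cB$ the terms linear in $\phi_\e$ vanish as above, and the quadratic terms are $O(\e^{2k})$ because $2k<n-1$. Finally $|\cQ_r(\phi)|\leq C\Lambda(r)$, so the estimate for $E$ follows from \eqref{eq:I}.
\end{proof}

Proposition \ref{prop:test} in case (B) thus follows, with $\eta_\e=\frac\theta2\e^{2k}\Lambda(\rho/\e)$, once we find $\theta>0$ and a correction $\phi$, depending continuously on $H$, such that
\begin{equation}\label{eq:goal}
\cQ_r(\phi)\leq-\theta\Lambda(r)\qquad\text{for all large }r.
\end{equation}

\subsection{Reduction to one variable}

Put
\[
m=n-3,\qquad\mu=\omega^{-m/2},\qquad Z=A(x,x)D^{-n/2},\qquad\mathcal L=-\Delta-n(n+2)KD^{-2}.
\]
Since $\tr A=0$, direct differentiation gives
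\begin{equation}\label{eq:Z}
\mathcal LZ=2nD^{-1}Z,\qquad\pa_tZ=-n(t+H)D^{-1}Z,\qquad A_{ab}\pa_a\pa_bU=n(n-2)D^{-1}Z.
\end{equation}
In particular, $Z$ satisfies the linearized boundary condition $-\pa_tZ=nHD^{-1}Z$ on $\{t=0\}$.

\begin{lemma}\label{lem:reduce}
Let $\bar f\in\R$ and $\phi=-\frac{n-2}{4}(f+\bar f)Z$. Then $\phi$ is a correction, and
\[
\cQ_r(\phi)=\frac{c_nC_0|A|^2}{8}\int_0^r\Big(\frac{m(f-\bar f)^2}{\omega}-f'^2\Big)\mu\,dt-\frac{c_n}{4}\int_{B_r^+}|\pa P|^2U^2+O(r^{2k+2-n}),
\]
where $C_0=\int_{\R^{n-1}}(1+|x|^2)^{2-n}dx$.
\end{lemma}

\begin{proof}
Write $\phi=-\frac{n-2}2pZ$ with $p=\frac12(f+\bar f)$. The bound \eqref{eq:growth} is clear. The term containing $P$ is already in final form, so we omit it. All integrands in \eqref{eq:Q} are $O((1+|y|)^{2k+2-2n})$. Hence we may replace $B_r^+$ by the slab $\R^{n-1}\times(0,r)$, and $B_r'$ by $\R^{n-1}$, with an error $O(r^{2k+2-n})$.

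For fixed $t$, the integrals over $\R^{n-1}$ of $\Div_x(A(x,x)D^{-j}Ax)$, for $j=n-1$ and $j=n$, and of $\Div_x(D^{2-n}A^2x)$ vanish. This gives
\begin{gather}
\int|Ax|^2D^{-n}dx=n\int D^{-1}Z^2dx,\label{eq:m1}\\
\int Z^2dx=\frac1{n-1}\int|Ax|^2D^{1-n}dx=\frac{|A|^2}{2(n-1)(n-2)}\int U^2dx.\label{eq:m2}
\end{gather}
By scaling, $\int U^2dx=C_0\mu$. Differentiating \eqref{eq:m2} with respect to the parameter $\omega$, we also get
\begin{equation}\label{eq:m3}
n\int D^{-1}Z^2dx=\frac{m}{2\omega}\int Z^2dx.
\end{equation}

Now use $|\nabla(pZ)|^2=p'^2Z^2+\nabla Z\cdot\nabla(p^2Z)$ and integrate by parts. By \eqref{eq:Z}, the boundary terms on $\{t=0\}$ cancel, and the one on $\{t=r\}$ is $O(r^{2k+2-n})$. So, up to this error, the first line of \eqref{eq:Q} equals
\[
\frac{(n-2)^2}{4}\iint\big(p'^2Z^2+2np^2D^{-1}Z^2\big)\,dx\,dt.
\]
By \eqref{eq:Z} and \eqref{eq:m1}, for each $t$ we have
\begin{align*}
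-2f\int A_{ab}\pa_aU\pa_b\phi\,dx&=-n(n-2)^2fp\int D^{-1}Z^2dx,\\
\frac12f^2\int|A\nabla_xU|^2dx&=\frac{n(n-2)^2}{2}f^2\int D^{-1}Z^2dx.
\end{align*}
The three terms containing $D^{-1}Z^2$ form a square. Using \eqref{eq:m2} and \eqref{eq:m3}, the total is
\[
\frac{c_nC_0|A|^2}{2}\int_0^r\Big(\frac{m(p-f)^2}{\omega}+p'^2-\frac12f'^2\Big)\mu\,dt.
\]
Substituting $p=\frac12(f+\bar f)$ gives the claim.
\end{proof}

\subsection{The orders $2k<n-2$}

The next inequality belongs to the family of weighted Poincar\'e inequalities for Cauchy measures; see Bobkov and Ledoux \cite{BL}. We need the precise constant, strictness on the half-line, and all signs of $K$, so we include the proof.

\begin{lemma}\label{lem:poincare}
Suppose that $2k<m+1$, and let $\bar f$ be the mean of $f$ on $(0,\infty)$ with respect to $\mu\,\omega^{-1}dt$. Then
\[
m\int_0^\infty(f-\bar f)^2\frac{\mu}{\omega}\,dt<\int_0^\infty f'^2\mu\,dt.
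\]
\end{lemma}

\begin{proof}
Let $F(t)=\int_t^\infty(f-\bar f)\mu\,\omega^{-1}$. Then $F(0)=0$, $F\not\equiv0$, and $F=O(t^{k-m-1})$ at infinity. As $2k<m+1$, all integrals below converge and the boundary terms at infinity vanish. We have
\[
X:=\int_0^\infty(f-\bar f)^2\frac\mu\omega=\int_0^\infty\frac{\omega}{\mu}F'^2=\int_0^\infty f'F.
\]
From $\mu'/\mu=-m(t+H)/\omega$ we get the pointwise identity
\[
\omega\mu\Big[\Big(\frac F\mu\Big)'\Big]^2=\frac\omega\mu F'^2-m\frac{F^2}{\mu}+m\Big(\frac{(t+H)F^2}{\mu}\Big)'.
\]
The function $F/\mu$ is not constant, because it vanishes at $0$ but not identically. Integration therefore gives $m\int F^2/\mu<X$. By the Cauchy--Schwarz inequality,
\[
X^2\leq\int_0^\infty f'^2\mu\int_0^\infty\frac{F^2}{\mu}<\frac Xm\int_0^\infty f'^2\mu.\qedhere
\]
\end{proof}

If $2k<n-2=m+1$, use this $\bar f$ in Lemma \ref{lem:reduce}. Since $A$ and $P$ do not both vanish, $\cQ_r(\phi)$ converges to a negative limit as $r\to\infty$. The limit is continuous in $H$ and the convergence is uniform on $\cJ$. This proves \eqref{eq:goal}.

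\subsection{The order $2k=n-2$}

Now $m=2k-1$, and we take $\bar f=0$. As $t\to\infty$,
\[
\Big(\frac{mf^2}{\omega}-f'^2\Big)\mu=\frac{m-k^2}{t}+O(t^{-2})=-\frac{(k-1)^2}{t}+O(t^{-2}).
\]
If $P\neq0$, then $k=2$ and $n=6$, so $\int_{B_r^+}|\pa P|^2U^2$ is comparable to $\log r$. Hence Lemma \ref{lem:reduce} gives \eqref{eq:goal} whenever $k\geq2$.

There remains the case $k=1$, $n=4$, in which $P=0$ and $A\neq0$. The correction $\phi_0=-\frac12tZ$ only gives $\cQ_r(\phi_0)=O(1)$, so we perturb it by $\phi_1=A(x,x)D^{-3/2}$. By \eqref{eq:Z},
\begin{gather*}
\mathcal L\phi_0+tA_{ab}\pa_a\pa_bU=-4HD^{-1}Z=O\big((1+|y|)^{-4}\big),\\
-\pa_t\phi_0-4HD^{-1}\phi_0=\tfrac12Z\quad\text{on }\{t=0\}.
\end{gather*}
Integrate by parts in the term of $\cQ_r(\phi_0-s\phi_1)$ that is linear in $s$. Since $\phi_1=O((1+|y|)^{-1})$, the contributions of the interior and of $\{|y|=r\}$ are bounded. So for $0<s<1$,
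\[
\cQ_r(\phi_0-s\phi_1)\leq-s\int_{B_r'}A(x,x)^2D^{-7/2}dx+Cs^2\log r+C.
\]
The integral is over a ball in $\R^3$, and it grows like a positive multiple of $\log r$. A small fixed $s$ therefore gives \eqref{eq:goal}. The proof of Proposition \ref{prop:test} is complete.

\section{Non-negative scalar curvature}\label{sec:pos}

Let $(K,H)$ be admissible with $K\geq0$. With $\sigma=s^{2/(n-2)}$,
\begin{equation}\label{eq:ray}
\frac{d}{ds}I[su]=2s\big(E[u]-(n-2)H\cB[u]\sigma-n(n-2)K\cA[u]\sigma^2\big).
\end{equation}
If $\cA[u],\cB[u]>0$, the polynomial in parentheses has exactly one positive root, and that root is simple. So $s\mapsto I[su]$ has a unique positive critical point, which is a non-degenerate global maximum. In particular, every positive solution $u$ satisfies $I[u]=\max_sI[su]\geq\ell$. Also $\ell>0$, by the Sobolev and trace inequalities.

\begin{lemma}\label{lem:compact}
If $\ell<S$, then \eqref{eq:main} has a positive solution with $I[u]=\ell$.
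\end{lemma}

\begin{proof}
Let $K>0$, and rescale so that $K=1$. Then $c_n^{-1}I$ is the functional of \cite{CRS} with $c=(n-2)H$. By \cite[Lemma 2.1]{CRS}, which refines a lemma of Han and Li, every Palais--Smale sequence for $I$ at a level below $S$ has a strongly convergent subsequence. If $\max_sI[sw]<S$, the Mountain Pass Lemma thus gives a positive solution with energy in $[\ell,\max_sI[sw]]$. Letting $\max_sI[sw]\to\ell$ and applying the same compactness to these solutions, we obtain the claim.

If $K=0$, then $\max_sI[su]$ is an increasing function of $E[u]/\cB[u]^{2/2^\#}$. So $\ell<S$ means that the infimum of this quotient is smaller than on the ball. The infimum is then attained, by Escobar \cite[Proposition 2.1]{E3}, and a multiple of the minimizer is the required solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:level}, and of Theorem \ref{thm:main} for $K\geq0$]
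On the hemisphere, positive solutions exist, and all have energy $S$ by the Liouville theorem. So $\ell\leq S$ there, and Lemma \ref{lem:compact} excludes $\ell<S$.

Otherwise apply Proposition \ref{prop:test} with $\cJ=\{H\}$. Put $F_\e(s)=I[su_{\e,H}]$, and let $F_0(s)$ be the energy of $sU$ on $\Rn$. By \eqref{eq:ray}, the maximum point of $F_\e$ tends to $1$, and $F_0(s)\leq S-\theta(s-1)^2$ near $s=1$ for some $\theta>0$. By \eqref{eq:test1}, we have $F_\e'-F_0'=o(\sqrt{\eta_\e})$ near $s=1$. Together with \eqref{eq:test2}, this gives
\[
F_\e(s)\leq S-\theta(s-1)^2-\eta_\e+o(\sqrt{\eta_\e})\,|s-1|\leq S-\tfrac12\eta_\e
\]
for $s$ near $1$ and $\e$ small. Hence $\ell<S$, and Lemma \ref{lem:compact} applies.
\end{proof}

\section{Negative scalar curvature}\label{sec:neg}

By scaling we may assume $K=-1$ and $H>1$. We may also assume that $M$ is not conformal to the hemisphere. Since the Yamabe constant is positive, we can choose $g\in[g_0]$ with $R_g>0$ and $h_g=0$.

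\subsection{The mountain pass level}

\begin{lemma}\label{lem:path}
There is a continuous path $\Pi:[0,1]\to H^1(M)$ with $\Pi(0)=0$, $I_H[\Pi(1)]<0$ and $\max I_H\circ\Pi<S(H)$.
\end{lemma}

\begin{proof}
For $H'>1$, the value of $I_H$ at $U_{H'}$ on $\Rn$ is
\[
\Phi(H')=S(H')+\beta(H'-H)\cB_0(H'),\qquad\text{where }\cB_0(H')=C(H'^2-1)^{-\frac{n-1}{2}}.
\]
As $U_{H'}$ is a critical point of $I_{H'}$, we have $S'=-\beta\cB_0$. Hence $\Phi'(H')=\beta(H'-H)\cB_0'(H')$. Since $\cB_0'<0$, and $\cB_0\to\infty$ as $H'\downarrow1$, we get $\Phi\to-\infty$ as $H'\downarrow1$. Moreover $E_0$ and $\cA_0$ tend to $0$ as $H'\to\infty$. So we can choose $1<H_1<H<H_2$ with
\[
\Phi(H_1)<0,\qquad E_0(H_2)+(n-2)^2\cA_0(H_2)<S(H).
\]
On $\cJ=[H_1,H_2]$ we have $\Phi(H')\leq S(H)-\theta(H'-H)^2$ for some $\theta>0$. By Proposition \ref{prop:test}, for small $\e$ and all $H'\in\cJ$,
\begin{align*}
I_H[u_{\e,H'}]&=I_{H'}[u_{\e,H'}]+\beta(H'-H)\cB[u_{\e,H'}]\\
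&\leq\Phi(H')-\eta_\e+o(\sqrt{\eta_\e})\,|H'-H|<S(H).
\end{align*}
The same estimate gives $I_H[u_{\e,H_1}]<0$. On the segment from $0$ to $u_{\e,H_2}$ we have $I_H\leq E[u_{\e,H_2}]+(n-2)^2\cA[u_{\e,H_2}]<S(H)$. Let $\Pi$ run along this segment and then along $u_{\e,H'}$ as $H'$ decreases from $H_2$ to $H_1$.
\end{proof}

Put $\alpha=n-2$. For $2<q\leq2^\#$ define
\[
I_{q,H'}[u]=E[u]+\alpha^2\int_Mu_+^{2q-2}-\frac{2\alpha H'}{q}\int_{\pa M}u_+^q.
\]
Then $I_{2^\#,H}=I_H$. For $q<2^\#$ both exponents are subcritical, and the non-zero critical points are the smooth positive solutions of
\begin{equation}\label{eq:sub}
\Delta u=c_nR_gu+(q-1)\alpha^2u^{2q-3}\ \text{ in }M,\qquad\pa_\nu u=\alpha H'u^{q-1}\ \text{ on }\pa M.
\end{equation}

\begin{lemma}\label{lem:approx}
There are $\kappa>0$, sequences $q_j\uparrow2^\#$ and $H_j'\to H$, and positive solutions $u_j$ of \eqref{eq:sub} with these parameters, such that $\kappa\leq I_{q_j,H_j'}[u_j]\leq S(H)-\kappa$.
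\end{lemma}

\begin{proof}
For $(q,H')$ near $(2^\#,H)$, the trace inequality gives $I_{q,H'}\geq\frac12E$ on a fixed ball about $0$. Also $I_{q,H'}\to I_H$ uniformly on the compact image of $\Pi$. So $I_{q,H'}[\Pi(1)]<0$, and the mountain pass level for paths from $0$ to $\Pi(1)$ lies in $[\kappa,S(H)-\kappa]$, with $\kappa>0$ independent of $(q,H')$.

For fixed $q<2^\#$, the functional is a coercive $C^1$ functional minus $H'$ times a non-negative $C^1$ functional. For such a family with mountain pass geometry, Jeanjean's theorem \cite[Theorem 1.1]{J} gives a bounded Palais--Smale sequence at the mountain pass level for almost every $H'$. The relevant embeddings are compact, so a subsequence converges strongly to a critical point at that level.
\end{proof}

\subsection{An a priori estimate}

Let $t$ be the distance to $\pa M$. Choose $0\leq\chi(t)\leq1$, supported in a geodesic collar and equal to $1$ near $t=0$. For a positive solution $u$ of \eqref{eq:sub}, let $\nabla^\top u=\nabla u-u_t\nabla t$ in the collar, and put
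\begin{gather*}
\mathsf P=\int_M\chi u_t^2,\quad\ \mathsf T=\int_M\chi|\nabla^\top u|^2,\quad\ \mathsf V=\alpha^2\int_Mu^{2q-2},\quad\ \mathsf B=\frac{2\alpha H'}{q}\int_{\pa M}u^q,\\
\cR=\int_M\big(u^2+u^q+t|\nabla u|^2+tu^{2q-2}\big).
\end{gather*}
Since $1-\chi\leq Ct$, we have $E[u]=\mathsf P+\mathsf T+O(\cR)$.

\begin{lemma}\label{lem:apriori}
Uniformly for $(q,H')$ near $(2^\#,H)$, the positive solutions of \eqref{eq:sub} satisfy
\begin{gather}
I_{q,H'}[u]=\Big(2-\frac4q\Big)\mathsf T+O(\cR),\label{eq:IT}\\
E[u]+\mathsf V\leq C\big(1+|I_{q,H'}[u]|\big).\label{eq:bound}
\end{gather}
\end{lemma}

\begin{proof}
Testing \eqref{eq:sub} with $u$ gives
\begin{equation}\label{eq:id1}
\mathsf P+\mathsf T+(q-1)\mathsf V=\frac q2\mathsf B+O(\cR).
\end{equation}
Let $\xi=t\chi$ and $X=\xi\nabla t$. Then $X=0$ on $\pa M$, $\nabla X=\chi\,dt\otimes dt+O(t)$ and $\Div X=1+O(t)$. Testing \eqref{eq:sub} with $X(u)$ gives
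\[
\int_M\Big(\nabla X(\nabla u,\nabla u)-\frac12\big(|\nabla u|^2+\alpha^2u^{2q-2}\big)\Div X-\frac{c_n}{2}u^2\Div(R_gX)\Big)=0,
\]
that is,
\begin{equation}\label{eq:id2}
\mathsf P=\mathsf T+\mathsf V+O(\cR).
\end{equation}
Together with \eqref{eq:id1}, this yields
\begin{equation}\label{eq:id3}
\mathsf B=\frac4q\mathsf T+2\mathsf V+O(\cR).
\end{equation}
Since $I_{q,H'}[u]=E[u]+\mathsf V-\mathsf B$, we obtain \eqref{eq:IT}.

Next we prove a linear isoperimetric inequality. Since $R_g>0$, equation \eqref{eq:sub} implies
\[
\frac1q\Delta(u^q)\geq(q-1)u^{q-2}\big(|\nabla u|^2+\alpha^2u^{2q-2}\big)\geq\alpha\,|\nabla(u^{2q-2})|.
\]
Multiply by $\xi\geq0$ and integrate. On $\pa M$ we have $\xi=0$ and $\pa_\nu\xi=-1$, so
\[
\frac1q\int_{\pa M}u^q+\frac1q\int_Mu^q\Delta\xi\geq-\alpha\int_MX(u^{2q-2})=\alpha\int_Mu^{2q-2}\Div X.
\]
Hence $\mathsf B\geq2H'\mathsf V-C\cR$. Comparing with \eqref{eq:id3}, we find
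\[
2(H'-1)\mathsf V\leq\frac4q\mathsf T+C\cR.
\]
Now $H'-1$ and $2-4/q$ are bounded below by positive constants. So \eqref{eq:id2} and \eqref{eq:IT} give
\begin{equation}\label{eq:pre}
E[u]+\mathsf V\leq C\big(|I_{q,H'}[u]|+\cR\big).
\end{equation}

Finally, $\Delta u\geq(q-1)\alpha^2u^{2q-3}$, and $2q-3$ stays above a constant larger than $1$. By the Keller--Osserman estimate and interior regularity, $u$ is uniformly bounded in $C^2$ on each set $\{t\geq\e\}$. Also $u^2+u^q\leq\e u^{2q-2}+C_\e$. Therefore $\cR\leq C\e(E[u]+\mathsf V)+C_\e$ for every $\e>0$, and \eqref{eq:pre} implies \eqref{eq:bound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $K<0$]
By Lemma \ref{lem:apriori}, the solutions $u_j$ of Lemma \ref{lem:approx} are bounded in $H^1(M)$. A subsequence converges weakly to some $u\geq0$, and almost everywhere in $M$ and on $\pa M$. The functions $u_j^{2q_j-3}$ are bounded in $L^{2n/(n+2)}(M)$, and $u_j^{q_j-1}$ are bounded in $L^{2(n-1)/n}(\pa M)$. So $u$ is a weak solution of \eqref{eq:main}. If $u\not\equiv0$, it is smooth and positive, and we are done.

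Suppose that $u\equiv0$. Then $u_j\to0$ in $L^{2^\#}(M)$, and in $C^1$ on compact subsets of the interior. Since $E[u_j]$ and $\mathsf V_j$ are bounded, it follows that $\cR_j\to0$. By \eqref{eq:IT},
\begin{equation}\label{eq:limit}
I_{q_j,H_j'}[u_j]=\frac{2}{n-1}\mathsf T_j+o(1).
\end{equation}
Let $M_j=\max u_j$. If $M_j$ were bounded along a subsequence, then $\mathsf B_j\to0$ along it, and \eqref{eq:id1} would give $\mathsf T_j\to0$. This contradicts $I_{q_j,H_j'}[u_j]\geq\kappa$. So $M_j\to\infty$.

As $u_j$ is subharmonic, its maximum is attained on $\pa M$. In Fermi coordinates centered at a maximum point, put
\[
\lambda_j=M_j^{2-q_j}\to0,\qquad v_j(y)=M_j^{-1}u_j(\lambda_jy).
\]
Then $0<v_j\leq v_j(0)=1$, and this rescaling preserves both nonlinear terms in \eqref{eq:sub}. By elliptic estimates, a subsequence converges in $C^2_{\rm loc}$, up to the boundary, to a positive solution $v$ of \eqref{eq:main} on $\Rn$. By the Liouville theorem, $v$ is a translate and dilate of $U$. Since $q_j\leq2^\#$, we have $M_j^2\lambda_j^{n-2}\geq1$ for large $j$. So for every $r>0$,
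\[
\liminf_j\mathsf T_j\geq\liminf_jM_j^2\lambda_j^{n-2}\int_{B_r^+}|\nabla_xv_j|^2\geq\int_{B_r^+}|\nabla_xv|^2.
\]
Let $r\to\infty$. Then \eqref{eq:limit} and \eqref{eq:ST} give $\liminf I_{q_j,H_j'}[u_j]\geq S(H)$, which contradicts Lemma \ref{lem:approx}.
\end{proof}

\appendix
\section{Appendix}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:first}]
The bounds on $\gamma$ make all integrals below converge and all boundary terms at infinity vanish. If $\gamma=\psi\delta$, conformal invariance shows that the derivative is $I'[U](\frac{n-2}{4}\psi U)=0$. So we may assume $\gamma_{jj}=0$.

Then the first variations of the volume element, the area element, $R$ and $2(n-1)h$ are $0$, $-\frac12\gamma_{nn}$, $\pa_i\pa_j\gamma_{ij}$ and $\pa_n\gamma_{nn}$, respectively. The derivative is therefore
\[
\int_{\Rn}\big(c_n\pa_i\pa_j\gamma_{ij}\,U^2-\gamma_{ij}\pa_iU\pa_jU\big)+\int_{\R^{n-1}}\Big(c_n\pa_n\gamma_{nn}\,U^2+\frac{\beta H}{2}\gamma_{nn}U^{2^\#}\Big).
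\]
Integrate by parts twice, using $\gamma_{an}=0$ on the boundary. The interior term vanishes by \eqref{eq:trace}, and what remains is
\[
\int_{\R^{n-1}}\gamma_{nn}\Big(c_n\pa_n(U^2)+\frac{\beta H}{2}U^{2^\#}\Big).
\]
This is zero because $\pa_nU=-(n-2)HU^{n/(n-2)}$ on the boundary and $2(n-2)c_n=\beta/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:collar}]
In a geodesic collar, $\Delta_gt=\frac12\pa_t\log\det g_t$. So it is enough to achieve $\Delta_gt=O(t^{N-1})$. Start with any $g\in[g_0]$ inducing $\bar g$, and suppose that $\Delta_gt=\psi(x)t^{j-1}+O(t^j)$ for some $j\geq1$. Let $\tilde g=e^{2w}g$, where $w=\varphi(x)t^j$ near $\pa M$. This metric still induces $\bar g$. Its distance function $\tilde t$ solves $|\nabla\tilde t|_g^2=e^{2w}$, and comparing Taylor coefficients gives $\tilde t=t+\frac{\varphi}{j+1}t^{j+1}+O(t^{j+2})$. Therefore
\[
\Delta_{\tilde g}\tilde t=e^{-2w}\big(\Delta_g\tilde t+(n-2)\langle\nabla w,\nabla\tilde t\rangle_g\big)=\big(\psi+(n-1)j\varphi\big)t^{j-1}+O(t^j).
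\]
The choice $\varphi=-\psi/((n-1)j)$ gives $\Delta_{\tilde g}\tilde t=O(\tilde t^{\,j})$. The lemma follows by induction on $j$.
\end{proof}

\end{document}
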